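\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,cite,hyperref}
\usepackage[margin=25mm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\p}{\mathbb{P}}
\newcommand{\esp}{\mathbb{E}}
\newcommand{\T}{{\bf T}}
\newcommand{\A}{\mathfrak{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\x}{\mathbf{x}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\title[Mobility Edges in One Dimension]{Sharp Mobility Edges for a One-dimensional Continuum Anderson Model with Rapidly Decaying Correlations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\thanks{{\it Key words and phrases.} Anderson model, correlated disorder, mobility edge, dynamical localization.}
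\thanks{AMS 2020 {\it subject classifications}. 82B44, 47B80, 34L40}

\begin{document}

\begin{abstract}
Given a finite union $J$ of compact intervals of positive energies, we construct a bounded mixing random potential on the line whose spectrum is purely absolutely continuous in $J$ and dense pure point at all other positive energies. It is a weak alloy-type potential plus a second order correction, and its correlations decay at a stretched exponential rate. We prove dynamical localization away from $J$ and a discrete set.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A mobility edge is an energy at which the spectrum of a random Schr\"odinger operator changes from dense pure point to absolutely continuous. It is the spectral form of the metal--insulator transition associated with Anderson's work \cite{An58}. Independent disorder on the line has no such edge, since it localizes every state \cite{GMP,KS,CKM,DSS}.

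Physicists have long asked whether correlations can change this. In the Born approximation, the inverse localization length at energy $k^2$ is proportional to the power spectrum of the disorder at frequency $2k$. Izrailev and Krokhin \cite{IK} concluded that removing a band of frequencies from the disorder creates a window of extended states with prescribed edges (see \cite{IKM} for a review). Higher orders of perturbation theory restore backscattering in the models that have been examined, so these edges are now called \emph{effective} \cite{Lu,Va}. Whether disordered layered media can be exactly transparent is still being discussed \cite{KST}. This leaves the following question: \emph{can an ergodic potential on the line with rapidly decaying correlations have a true mobility edge?}

The rigorous theory gives strong restrictions. Kotani \cite{Ko} showed that an ergodic potential with absolutely continuous spectrum is determined by its restriction to a half-line. The Kotani--Last conjecture asserted that it must even be almost periodic. This was disproved in \cite{Av,VY,DY}, and Avila \cite{Av} obtained weakly mixing examples. In the other direction, Lyapunov exponents are positive for various strongly mixing potentials \cite{SSB,ADZ}. In particular, a non-constant H\"older function on a subshift of finite type with a fixed point gives, under natural assumptions on the measure, only a discrete set of zeros \cite{ADZ}. Exact mobility edges are known for quasi-periodic models \cite{WXYZZ}, whose correlations do not decay. Critically decaying random potentials, which are not ergodic, have an edge between point and singular continuous spectrum \cite{KLS}. Disordered reflectionless profiles built from solitons appear in the physics literature \cite{KHP}. We are not aware of a proof that a non-trivial mixing potential can have any absolutely continuous spectrum.

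We answer the question affirmatively, with edges at arbitrarily prescribed positive energies. We start from a weak alloy-type potential from which a band of frequencies has been removed, as in \cite{IK}, and add a nonlinear correction of second order. The correction cancels backscattering inside the window exactly. Outside the window we prove localization right up to the edges.

The proof of localization builds on the mechanism used by Bourget, Moreno Flores and Taarabt \cite{BMT} for decaying potentials, which goes back to \cite{CKM}. One cuts the line into blocks, shows that a block lowers a negative moment of the transfer matrix, and multiplies these gains by conditioning. The blocks need not have the same law. This matters here because we freeze most of the disorder to remove the long-range dependence, and so destroy stationarity. Near the edges the gain cannot be read from a Pr\"ufer expansion. We obtain it instead from the unitary action of $SL_2(\R)$, as in \cite{SVW,Go}, combined with holonomies, as in \cite{ADZ}. The correlator is then bounded by a two-box argument in the style of \cite{vDK}, in place of the fractional moment method used in \cite{BMT}.

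The correction is constructed by a Newton scheme. As in \cite{AFK}, the scheme conjugates to non-constant rotations. Its linear step uses the classical Wronskian identity for squares of solutions (see \cite{PT}) and almost analytic cut-offs \cite{Dy}.

\subsection*{Structure of the article}
Section \ref{sec:model} introduces the potential and states the theorems. Section \ref{sec:KAM} constructs the correction. Section \ref{sec:TM} shows that the growth of transfer matrices is almost additive, and Section \ref{sec:NM} estimates their negative moments. Dynamical localization is proved in Section \ref{sec:DL} and the spectral statement in Section \ref{sec:spec}. Two appendices collect deterministic lemmas.

\section{Model and main results}\label{sec:model}

Fix a finite union $J\subset(0,\infty)$ of non-degenerate compact intervals. We write $\widehat f(\xi)=\int f(x)\e^{-i\xi x}dx$. For a solution of $-\psi''+V\psi=E\psi$ we put $\Psi=(\psi,\psi')$, and we define the transfer matrices by $\T(y,x;E)\Psi(x)=\Psi(y)$.

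Let $\B$ be the set of continuous functions $X:\R\to[-1,1]$, with the translations $\tau_xX=X(\cdot+x)$ and the metric
\[
d(X,Y)=\sup_{y}\e^{-\sqrt{|y|}}|X(y)-Y(y)| .
\]
Let $\A$ be the Banach algebra of Lipschitz functions $f:\B\to\C$, with norm $\|f\|=\sup|f|+\operatorname{Lip}f$. Note that
\begin{equation}\label{eq:shift}
\|f\circ\tau_x\|\le \e^{\sqrt{|x|}}\|f\| .
\end{equation}
Our first result is deterministic. It turns any weak bounded potential into one that is transparent on $J$.

\begin{theorem}\label{thm:transparent}
There are constants $\lambda_0,p_0,C>0$, a real even function $\kappa$ with $\int|\kappa|\e^{\sqrt{|x|}}dx<\infty$, and real functions $\mathcal N_\lambda\in\A$, $0<\lambda\le\lambda_0$, with the following properties.
\begin{enumerate}
\item The symbol $p=p_0-\widehat\kappa$ of the filter $\Pi X=p_0X-\kappa*X$ satisfies $p(0)=p_0$. Moreover $p(2k)=0$ if $k^2\in J$, and $p(2k)>0$ otherwise.
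\item $\|\mathcal N_\lambda\|\le C\lambda^2$ and $|\mathcal N_\lambda(X)|\le C\lambda^2\|X\|_\infty^2$.
\item For every $X\in\B$, the transfer matrices of the potential
\begin{equation}\label{eq:VX}
x\longmapsto\lambda\,\Pi X(x)+\mathcal N_\lambda(\tau_xX)
\end{equation}
satisfy $\|\T(y,x;E)\|\le C$ for all $x,y\in\R$ and $E\in J$.
\end{enumerate}
\end{theorem}

We apply this to an alloy. Let $(\omega_n)_{n\in\Z}$ be i.i.d.\ with a density $\rho$ of bounded variation whose support is $[-1,1]$, for instance the uniform density. Let $u\ge0$ be continuous and compactly supported, with $\sum_nu(x-n)=\frac12$. Put $X_\omega=\sum_n\omega_nu(\cdot-n)$ and $w=\Pi u$, so that $\widehat w=p\,\widehat u$. Our operator on $L^2(\R)$ is
\begin{equation}\label{eq:model}
H_\omega=-\Delta+V_\omega,\qquad
V_\omega(x)=\lambda\sum_{n\in\Z}\omega_nw(x-n)+\mathcal N_\lambda(\tau_xX_\omega).
\end{equation}
This formula makes sense for every $\omega\in[-2,2]^{\Z}$. We have
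\begin{equation}\label{eq:w}
\sum_nw(x-n)=\frac{p_0}2,\qquad \sum_n|w(x-n)|\e^{\sqrt{|x-n|}}\le C .
\end{equation}
With $d_x(\omega,\omega')=\sup_n\e^{-\sqrt{|x-n|}}|\omega_n-\omega_n'|$, Theorem \ref{thm:transparent} gives
\begin{equation}\label{eq:local}
|V_\omega(x)-V_{\omega'}(x)|\le C\lambda\, d_x(\omega,\omega'),\qquad
|\mathcal N_\lambda(\tau_xX_\omega)-\mathcal N_\lambda(\tau_xX_{\omega'})|\le C\lambda^2d_x(\omega,\omega'),
\end{equation}
with $C$ independent of $\lambda$. Thus $V_\omega$ is a continuous factor of an i.i.d.\ sequence. It is mixing under integer translations, and
\[
|\operatorname{Cov}(V_\omega(x),V_\omega(y))|\le C\e^{-\sqrt{|x-y|/2}}.
\]

Let $\Sigma$ be the almost sure spectrum, and let $L(E)=\lim_n\frac1n\esp\log\|\T_\omega(n,0;E)\|$ be the Lyapunov exponent. Our main result is the following.

\begin{theorem}\label{thm:main}
If $\lambda>0$ is small enough, then $[0,\infty)\subset\Sigma$ and the following holds almost surely.
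\begin{enumerate}
\item \textbf{Extended states.} The spectrum of $H_\omega$ is purely absolutely continuous in $J$.
\item \textbf{Localized states.} The spectrum of $H_\omega$ is pure point in $\R\setminus J$. Every eigenfunction $\psi$, with eigenvalue $E$, satisfies
\[
\limsup_{|x|\to\infty}|x|^{-1}\log\|\Psi(x)\|\le-L(E)<0 .
\]
\end{enumerate}
In particular, every boundary point of $J$ is a mobility edge.
\end{theorem}

To describe the dynamics, let $\chi_x$ be the indicator function of $[x,x+1]$, and set
\[
Q_\omega(x,y;I)=\sup\|\chi_xf(H_\omega)\chi_y\|,
\]
where the supremum runs over Borel functions with $|f|\le1_I$. Since $\widehat u$ is entire and $\widehat u(0)\neq0$, the set
\[
\mathcal E=\{k^2:\ k>0,\ 2k\in\pi\Z\text{ or }\widehat u(2k)=0\}
\]
is discrete. Put $\mathcal O=(\inf\Sigma,\infty)\setminus(J\cup\mathcal E)$.

\begin{theorem}\label{thm:DL}
If $\lambda>0$ is small enough, then for every compact interval $I\subset\mathcal O$ there are $c,C>0$ such that
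\[
\esp[Q_\omega(x,y;I)]\le C\e^{-c|x-y|^{1/8}}\qquad\text{for all }x,y\in\Z .
\]
\end{theorem}

In both theorems the required smallness of $\lambda$ depends only on $J$ and $u$. We make no claim of transparency for the uncorrected potential $\lambda\Pi X_\omega$, and we do not treat lattice operators.

Theorem \ref{thm:transparent} also gives examples that are mixing under all real translations. Take for $X$ the hyperbolic tangent of a stationary Ornstein--Uhlenbeck process. Then \eqref{eq:VX} is a factor of a mixing flow, and it is non-constant for small $\lambda$. The argument of Section \ref{sec:spec} shows that its spectrum is purely absolutely continuous in $J$.

\section{Transparent potentials and the Riccati equation}\label{sec:KAM}

This section proves Theorem \ref{thm:transparent}; the proof is completed at its end. Constants here depend only on $J$.

For $f,g\in\A$ we write $f'=g$ if $\frac d{dx}f(\tau_xX)=g(\tau_xX)$ for all $x$ and $X$. Let $\x(X)=X(0)$, so that $\|\x\|\le2$. Put
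\[
D_r=\{z\in\C:\ \dist(\re z,J)<r,\ |\im z|<r\}.
\]
Fix $r_0\in(0,1)$ so small that the rectangles of $D_{r_0}$ around different components of $J$ have disjoint closures, contained in $\{\re z>0\}$. For a function $f(X,z)$ on $\B\times D_r$, let
\[
\|f\|_r=\sup_{z\in D_r}\|f(\cdot,z)\|,\qquad f^*(X,z)=\overline{f(X,\bar z)} .
\]

Let $m_0=i\sqrt z$. We call $(V,m,F)$ an \emph{approximate solution on $D_r$} if $V\in\A$ is real, $m$ and $F$ are holomorphic in $z\in D_r$, $\|F\|_r<\infty$, and
\begin{equation}\label{eq:riccati}
m'+m^2=V-z+F,\qquad \|m-m_0\|_r+\|\partial_z(m-m_0)\|_r\le\eta_0 .
\end{equation}
Set $b=(m-m^*)/2i$. This function is close to $\sqrt z$ and is real for real $z$. We fix $\eta_0$ so small that $\re b\ge c_0$ and $\re\partial_zb\ge c_0$ for some $c_0>0$. Integrating from the real axis then gives
\begin{equation}\label{eq:sign}
\im b/\im z\ge c_0\qquad(z\in D_r\setminus\R).
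\end{equation}

Let $0<2\delta\le r\le r_0$. Lemma \ref{lem:cutoff} provides $\phi=\phi^*\in C_c^1(D_r)$, equal to $1$ on $D_{r-\delta/2}$ and with values in $[0,1]$ on $\R$, such that the measure $\nu=-\pi^{-1}\bar\partial\phi\,d^2z$ satisfies
\begin{equation}\label{eq:nu}
\int\e^{A/|\im z|}\,d|\nu|\le\e^{C_A/\delta^2}\qquad\text{for each }A>0 .
\end{equation}
We have $\overline{\int f\,d\nu}=\int f^*d\nu$. For $f$ holomorphic on $D_r$ and $E\in\C$, the Cauchy--Pompeiu formula reads
\begin{equation}\label{eq:CP}
\int f\,d\nu=0,\qquad\int\frac{f(z)}{z-E}\,\nu(dz)=(\phi f)(E).
\end{equation}

\begin{proposition}\label{prop:step}
Let $(V,m,F)$ be an approximate solution on $D_r$, and let $\epsilon=\|F\|_r$. There are a real $v\in\A$ and functions $Y,F_+$, holomorphic on $D_{r-\delta}$, such that
\[
(m+Y)'+(m+Y)^2=V+v-z+F_+ .
\]
With $M=\e^{C/\delta^2}$, they satisfy
\[
\|Y\|_{r-\delta}+\|\partial_zY\|_{r-\delta}\le M\epsilon,\qquad
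\|F_+\|_{r-\delta}\le M\epsilon^2,\qquad
\|v-\mathcal LF\|\le M\epsilon\|m-m_0\|_r .
\]
Here $\mathcal L$ is a real-linear map, independent of $V$ and $m$, with $\|\mathcal LF\|\le M\|F\|_r$. Moreover $(\mathcal L\x)(X)=(\kappa_\phi*X)(0)$, where $\kappa_\phi$ is real and even, $\widehat{\kappa_\phi}(\xi)=\phi(\xi^2/4)$ and $\int|\kappa_\phi|\e^{\sqrt{|x|}}dx\le M$.
\end{proposition}

\begin{proof}
\emph{Solving off the real axis.} For $z\in D_r$ with $\pm\im z>0$, define
\begin{equation}\label{eq:P}
P=\frac1b\int_0^{\pm\infty}\exp\Big(2i\int_0^tb\circ\tau_s\,ds\Big)\,\frac Fb\circ\tau_t\;dt .
\end{equation}
By \eqref{eq:shift} and \eqref{eq:sign}, the exponential has norm at most $C(1+|t|)\e^{\sqrt{|t|}-2c_0|t\im z|}$ in $\A$. Hence, for some constant $A$,
\begin{equation}\label{eq:Pbound}
\|P(\cdot,z)\|\le C\epsilon\,\e^{A/|\im z|}.
\end{equation}
Differentiating \eqref{eq:P} gives $(bP)'+2ib(bP)=-F/b$. By \eqref{eq:riccati}, $b'=-(m+m^*)b+(F-F^*)/2i$. Therefore
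\begin{equation}\label{eq:Peq}
P'=2m^*P+G,\qquad (P^*)'=2mP^*+G^*,\qquad G=-\frac F{b^2}-\frac{F-F^*}{2ib}P .
\end{equation}

\emph{An identity.} Let $(n,F_n,Q,G_n)$ stand for either $(m^*,F^*,P,G)$ or $(m,F,P^*,G^*)$, evaluated at $z$. In both cases
\[
n'+n^2=V-z+F_n,\qquad Q'=2nQ+G_n .
\]
For $E\in D_{r-\delta}$, write $m_E=m(\cdot,E)$ and $F_E=F(\cdot,E)$, and put
\[
K_n=1+\frac{(n-m_E)^2}{E-z}.
\]
Since $(n-m_E)'=-(n-m_E)(n+m_E)+E-z+F_n-F_E$, we have
\[
K_n'=-2(n+m_E)K_n+4n+\frac{2(n-m_E)(F_n-F_E)}{E-z}.
\]
Consequently,
\begin{equation}\label{eq:identity}
(QK_n)'+2m_EQK_n=4nQ+G_nK_n+\frac{2Q(n-m_E)(F_n-F_E)}{E-z}.
\end{equation}
The important feature is that the term $4nQ$ does not depend on $E$.

\emph{The correction.} Define
\[
v=\int(m^*P+mP^*)\,d\nu,\qquad Y(\cdot,E)=\frac14\int(PK_{m^*}+P^*K_m)\,d\nu .
\]
Then $v$ is real. On the support of $\nu$ we have $|E-z|\ge\delta/2$. So $Y$ is holomorphic in $E$, and \eqref{eq:nu} and \eqref{eq:Pbound} give the bounds on $Y$ and $\partial_EY$.

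Now integrate \eqref{eq:identity} against $\nu/4$ and add the two cases. The last term of \eqref{eq:identity} and the last term of $G$ contribute at most $\e^{C/\delta^2}\epsilon^2$ in norm. At $z=E$ we have $(m^*-m_E)^2=-4b^2$, while $K_m$ is holomorphic in $z$ on all of $D_r$. Thus \eqref{eq:CP} gives
\[
-\frac14\int\frac F{b^2}K_{m^*}\,d\nu=-F_E,\qquad\int\frac{F^*}{b^2}K_m\,d\nu=0 .
\]
We conclude that $Y'+2mY=v-F+R$, with $R$ holomorphic and $\|R\|_{r-\delta}\le\e^{C/\delta^2}\epsilon^2$. Take $F_+=R+Y^2$.

\emph{The linear part.} Let $\mathcal LF$ be given by the formula for $v$ with $m$ replaced by $m_0$. The function $b_s=\sqrt z+s(b-\sqrt z)$ satisfies \eqref{eq:sign} for $0\le s\le1$. Differentiating \eqref{eq:P} along this path produces an additional factor of norm at most $C(1+|t|)\e^{\sqrt{|t|}}\|m-m_0\|_r$. This only increases $A$ in \eqref{eq:Pbound}, and the bound on $v-\mathcal LF$ follows.

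Finally, take $m=m_0$ and $F=\x$, and put $k=\sqrt z$. Then
\[
m^*P=-\frac ik\int_0^{\pm\infty}\e^{2ikt}X(t)\,dt,
\qquad\text{so}\qquad
\int m^*P\,d\nu=\int\kappa^-(t)X(t)\,dt,
\]
where $|\kappa^-(t)|\le C\int\e^{-2c_0|t\im z|}d|\nu|$. By \eqref{eq:CP},
\[
\int\kappa^-(t)\e^{i\xi t}dt=\int\frac{\nu(dz)}{k(2k+\xi)}
=\int\frac{2k-\xi}{4k}\,\frac{\nu(dz)}{z-\xi^2/4}=\phi(\xi^2/4)\,1_{\xi<0}.
\]
So $\kappa_\phi=2\re\kappa^-$ has the stated Fourier transform. Its weighted bound follows from \eqref{eq:nu}.
\end{proof}

If we only iterated this step, the limit would be transparent on a neighbourhood of $J$ of unknown size. To obtain sharp edges, we shrink the domains to $J$ and add a little more of the input $X$ at each step.

\begin{proof}[Proof of Theorem \ref{thm:transparent}]
Let $r_j=r_0/(j+1)$, $\delta_j=r_j-r_{j+1}$ and $g_j=\exp(-(3/2)^j)$. Denote by $\phi_j$, $\mathcal L_j$ and $M_j\le\e^{C(j+1)^4}$ the objects attached to $(r_j,\delta_j)$. Then
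\[
\sum_jM_jg_j<\infty,\qquad B:=\sup_j9M_jg_j^2/g_{j+1}<\infty .
\]

Start from $(V_0,m_0,F_0)=(0,m_0,0)$. Suppose that $(V_j,m_j,F_j)$ is an approximate solution on $D_{r_j}$ with $\|F_j\|_{r_j}\le B\lambda^2g_j$. If $B\lambda\le1$, then
\[
(V_j+\lambda g_j\x,\ m_j,\ F_j-\lambda g_j\x)
\]
is an approximate solution with $\epsilon\le3\lambda g_j$. Proposition \ref{prop:step} applied to it yields $(V_{j+1},m_{j+1},F_{j+1})$, with
\[
\|F_{j+1}\|_{r_{j+1}}\le9M_j\lambda^2g_j^2\le B\lambda^2g_{j+1}.
\]
The increments of $m$ and $\partial_zm$ add up to at most $3\lambda\sum_jM_jg_j$, which is below $\eta_0$ for small $\lambda$. The induction therefore continues indefinitely, and
\[
\|V_{j+1}-V_j-\lambda g_j(\x-\mathcal L_j\x)\|\le C\lambda^2M_jg_j .
\]

Hence $V_j$ converges in $\A$ to $V(X)=\lambda\Pi X(0)+\mathcal N_\lambda(X)$, where $\|\mathcal N_\lambda\|\le C\lambda^2$, $p_0=\sum_jg_j$ and $\kappa=\sum_jg_j\kappa_{\phi_j}$. The symbol is
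\[
p(2k)=\sum_jg_j\big(1-\phi_j(k^2)\big).
\]
This proves (1), because the supports of the $\phi_j$ shrink to $J$. Every formula in the construction depends on $(\lambda,X)$ only through the function $\lambda X$. So $\mathcal N_\lambda(0)=0$ and $\mathcal N_\lambda(tX)=\mathcal N_{t\lambda}(X)$ for $0<t\le1$, which completes the proof of (2).

For $E\in J$, the functions $m_j(\cdot,E)$ converge in $\A$ to a solution of $m'+m^2=V-E$ with $|m|\le C$ and $\im m\ge c_0$. Then $\psi(x)=\exp\int_0^xm(\tau_tX)\,dt$ solves the Schr\"odinger equation with potential \eqref{eq:VX}. The Wronskian of $\re\psi$ and $\im\psi$ equals $|\psi|^2\im m$ and is constant. These two solutions and their derivatives are therefore bounded, and their Wronskian is at least $c_0$. This proves (3).
\end{proof}

\section{Asymptotics of transfer matrices}\label{sec:TM}

From now on $\lambda$ is fixed. We take it small enough for the proof of Lemma \ref{lem:wegner}, and such that $|V_\omega|\le1$. Constants may depend on $\lambda$ and on a compact energy interval $I$. We often omit $\omega$ and $E$ from the notation.

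A constant sequence $\omega\equiv t$ gives a constant potential $\lambda p_0t/2+O(\lambda^2t^2)$. We also take $\lambda$ so small that this constant has the sign of $t$.

The aim of this section is the following rate of convergence.

\begin{proposition}\label{prop:rate}
For $n\ge2$ and $E\in I$,
\[
nL(E)\le\esp\log\|\T(n,0;E)\|\le nL(E)+C\log n .
\]
In particular, $L$ is continuous.
\end{proposition}

Let $H_{\omega,\Lambda}$ be the Dirichlet restriction of $H_\omega$ to an interval $\Lambda$. Although $w$ changes sign, raising all the nearby couplings together raises the potential. This allows the usual argument of Wegner \cite{We}.

\begin{lemma}\label{lem:wegner}
There is $\ell_0$ with the following property. Let $\ell\ge\ell_0$, $|\Lambda|\le\ell$ and $S=\{n\in\Z:\dist(n,\Lambda)\le\ell\}$. For $E\in I$ and $\epsilon>0$,
\[
\p\big[\dist(E,\sigma(H_{\omega,\Lambda}))\le\epsilon\ \big|\ \omega_n,\ n\notin S\big]\le C\ell^2\epsilon .
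\]
\end{lemma}

\begin{proof}
By \eqref{eq:w}, we have $\sum_{n\in S}w(x-n)\ge p_0/4$ on $\Lambda$ if $\ell_0$ is large. By \eqref{eq:local}, for $0\le t\le1$ and small $\lambda$,
\[
V_{\omega+t1_S}-V_\omega\ge(\lambda p_0/4-C\lambda^2)t\ge\lambda p_0t/8\quad\text{on }\Lambda .
\]
Take $t=24\epsilon/(\lambda p_0)$. We may assume that $t\le1$ and $\epsilon\le1$. Let $n_\omega(E')$ count the eigenvalues of $H_{\omega,\Lambda}$ that are at most $E'$. Then $n_{\omega+t1_S}(E+\epsilon)\le n_\omega(E-2\epsilon)$. The probability is thus bounded by the conditional expectation of
\[
n_\omega(E+\epsilon)-n_{\omega+t1_S}(E+\epsilon).
\]
Both counts are at most $C\ell$. The laws of $\omega|_S$ and $\omega|_S+t$ are at total variation distance at most $C|S|t$, since $\rho$ has bounded variation.
\end{proof}

We measure cancellations in products of transfer matrices by
\begin{equation}\label{eq:Gamma}
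\Gamma(\Lambda,E)=\max_{x_1\le x_2\le x_3\text{ in }\Lambda}\frac{\|\T(x_3,x_2)\|\,\|\T(x_2,x_1)\|}{\|\T(x_3,x_1)\|}\ \ge1 .
\end{equation}
Lemmas \ref{lem:general}(1) and \ref{lem:wegner} give, for $|\Lambda|\le\ell$ and $\ell\ge2$,
\begin{equation}\label{eq:Gtail}
\p[\Gamma(\Lambda,E)>t]\le C\ell^2t^{-1/2},\qquad\esp\log\Gamma(\Lambda,E)\le C\log\ell .
\end{equation}

\begin{proof}[Proof of Proposition \ref{prop:rate}]
The sequence $a_n=\esp\log\|\T(n,0)\|$ is subadditive, so $a_n\ge nL$. By \eqref{eq:Gtail}, $a_{2n}\ge2a_n-C\log(2n)$. Iterating this,
\[
L\ge\frac{a_n}n-C\sum_{j\ge1}\frac{\log(2^jn)}{2^jn}.
\]
Thus $L$ is a locally uniform limit of the continuous functions $a_n/n$.
\end{proof}

\section{Negative moments estimates}\label{sec:NM}

This section has two results. The first is proved in Sections \ref{sec:mod} and \ref{sec:gain}, and the second in Section \ref{sec:LD}.

\begin{theorem}\label{thm:positive}
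$L(E)>0$ for every $E\in\mathcal O$.
\end{theorem}

\begin{proposition}\label{prop:LD}
For each $\epsilon>0$ there is $C$ such that, for all $E\in I$ and all perfect squares $N$,
\[
\p\big[\log\|\T(N,0;E)\|\le(L(E)-\epsilon)N\big]\le C\e^{-N^{1/6}/3}.
\]
\end{proposition}

\subsection{Local modifications of the disorder}\label{sec:mod}

We first show that each $E\in\mathcal O$ is strongly reflected by some configuration.

\begin{lemma}\label{lem:gap}
Let $E\in\mathcal O$. There are $\zeta\in[-1,1]^\Z$ and $c>0$ such that, for all $n>0$, every potential $U$ with $|U-V_\zeta|\le c$ on $[-n,n]$ satisfies $\|\T_U(n,-n;E)\|\ge c\e^{cn}$.
\end{lemma}

\begin{proof}
If $E\le0$, take $\zeta\equiv1$, for which $V_\zeta$ is a positive constant.

Let $E=k^2$ with $k>0$. Write $\psi=a_1\cos kx+a_2\sin kx$ and $\psi'=-ka_1\sin kx+ka_2\cos kx$. The equation becomes $a'=U\Xi a$, where
\[
\Xi(x)=\frac1{2k}\begin{pmatrix}-\sin2kx&\cos2kx-1\\ \cos2kx+1&\sin2kx\end{pmatrix}.
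\]
Take $\zeta_n=t\cos(2kn)$. By Theorem \ref{thm:transparent}(2), $V_\zeta=\lambda tU_1+O(t^2)$ with $U_1(x)=\re(\e^{2ikx}g(x))$. Here $g(x)=\sum_n\e^{-2ik(x-n)}w(x-n)$ is $1$-periodic with mean $\widehat w(2k)$. This mean is non-zero, since $E\notin J\cup\mathcal E$.

Because $2k\notin\pi\Z$, the averages of $U_1$ and $U_1\e^{-2ikx}$ over any interval of length $\ell$ are $O(1/\ell)$ and $\widehat w(2k)/2+O(1/\ell)$, respectively. So the average of $U_1\Xi$ is $A+O(1/\ell)$, where $A$ is a fixed symmetric, traceless, non-zero matrix. If $|U-V_\zeta|\le t^2$ and $t\ell\le1$, the propagator of $a$ over any such interval is
\[
1+\lambda t\ell\big(A+O(1/\ell)+O(t\ell)\big).
\]
Choose $\ell$ large and then $t$ small. In the eigenbasis of $A$, with the positive eigenvalue first, these matrices preserve the cone $|y_2|\le y_1$ and multiply $y_1$ by a factor bounded below by a constant larger than $1$.
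\end{proof}

Until the end of Section \ref{sec:gain}, we assume for a contradiction that $E\in\mathcal O$ and $L(E)=0$. Put
\[
h_n=\max_{x,y\in[-n,n]}\log\|\T(y,x)\|\le\log\|\T(n,-n)\|+2\log\Gamma([-n,n],E).
\]
Proposition \ref{prop:rate} and \eqref{eq:Gtail} give
\begin{equation}\label{eq:slow}
\esp[h_n]\le C\log n .
\end{equation}
By Markov's inequality and Borel--Cantelli along powers of $2$, almost surely $h_n\le C_\omega\log^3n$ for all $n\ge2$. Fix such an $\omega$.

Let $\Omega_l$ be the set of $\zeta\in[-1,1]^\Z$ that agree with $\omega$ outside $[-l,l]$. For $\zeta\in\Omega_l$, solve
\[
Y_\zeta'(x)=(V_\zeta-V_\omega)(x)\;\T_\omega(0,x)\begin{pmatrix}0&0\\1&0\end{pmatrix}\T_\omega(x,0)\,Y_\zeta(x),\qquad Y_\zeta(-\infty)=1 .
\]
By \eqref{eq:local}, the coefficient is at most $C\exp(-\sqrt{|x|-l}+C_\omega\log^3|x|)$ for $|x|\ge l+2$, so it is integrable. Hence $Y_\zeta(x)$ is jointly continuous on $\Omega_l\times[-\infty,\infty]$. Put $S(\zeta)=Y_\zeta(+\infty)\in SL_2(\R)$, and note that $S(\omega)=1$. Since $\T_\omega(x,0)Y_\zeta(x)$ is a fundamental matrix for $V_\zeta$,
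\begin{equation}\label{eq:Sn}
\T_\zeta(n,-n)=\T_\omega(n,0)\,S_n(\zeta)\,\T_\omega(0,-n),\qquad
S_n(\zeta):=Y_\zeta(n)Y_\zeta(-n)^{-1}\longrightarrow S(\zeta).
\end{equation}
Let $l_\pm=l\pm\sqrt l$. The integral of the coefficient over $|x|\ge l_+$ tends to $0$ as $l\to\infty$. Therefore, uniformly in $\zeta\in\Omega_l$,
\begin{equation}\label{eq:tails}
Y_\zeta(x)=1+o(1)\quad(x\le-l_+),\qquad Y_\zeta(x)=(1+o(1))S(\zeta)\quad(x\ge l_+).
\end{equation}

\begin{lemma}\label{lem:noinv}
Almost surely, no probability measure on the projective line is invariant under all the matrices $S(\zeta)$, $\zeta\in\bigcup_l\Omega_l$.
\end{lemma}

\begin{proof}
Suppose that $\mu$ is such a measure. For $\zeta\in[-1,1]^\Z$, let $\zeta^l\in\Omega_l$ be equal to $\zeta$ on $[-l,l]$. By \eqref{eq:local}, $|V_{\zeta^l}-V_\zeta|\le C\e^{-l^{1/4}}$ on $[-l_-,l_-]$.

Take $\zeta$ from Lemma \ref{lem:gap}. Then $\|\T_{\zeta^l}(l_+,-l_+)\|\ge c\e^{cl-C\sqrt l}$. By \eqref{eq:Sn} and \eqref{eq:tails}, $\|S(\zeta^l)\|\to\infty$. Along a subsequence, the normalized matrices converge to a matrix of rank one. As in Furstenberg's lemma \cite{Fu}, $\mu$ is then carried by the kernel and the range of this limit.

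Let $v$ span one of the at most two lines in the support of $\mu$. Join $\omega$ to any $\zeta\in\Omega_l$ by a segment. Along it the line through $S(\cdot)v$ varies continuously in a finite set, so it is constant. The total increment of the argument of $x\mapsto Y_\zeta(x)v$ thus lies in $\pi\Z$. It is continuous along the segment and vanishes at $\omega$, so it is zero. By \eqref{eq:tails}, the continuous argument of $Y_\zeta(\pm l_+)v$ is within $o(1)$ of that of $v$.

The lift of $\T_\omega(x,0)$ to arguments is increasing and commutes with translation by $\pi$. So the Pr\"ufer angles of the solutions $\T_\omega(x,0)Y_\zeta(x)v$ and $\T_\omega(x,0)v$ differ by less than $\pi$ at $x=\pm l_+$. We conclude that the number of zeros of a non-trivial solution in $[-l_+,l_+]$ is the same for all $\zeta\in\Omega_l$, up to a bounded error.

This is impossible. If $E>0$, apply the construction $\zeta\mapsto\zeta^l$ to $\zeta\equiv0$ and to $\zeta\equiv-1$. The corresponding constant potentials are $0$ and some $-a<0$. By Sturm comparison, the numbers of zeros are $2l\sqrt E/\pi+o(l)$ and $2l\sqrt{E+a}/\pi+o(l)$.

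If $\inf\Sigma<E\le0$, then $\zeta\equiv1$ gives $O(\sqrt l)$ zeros. On the other hand, some interval has a Dirichlet eigenvalue below $E$ with positive probability. By the ergodic theorem, $\omega$ itself almost surely gives at least $cl$ zeros for large $l$.
\end{proof}

\subsection{The gain of a block and the product of the gains}\label{sec:gain}

Let $d\theta$ be the uniform probability measure on the projective line, and let $e_\theta$ be a unit vector in the direction $\theta$. The formula
\[
(\pi(A)f)(\theta)=\|A^{-1}e_\theta\|^{-1}f(A^{-1}\theta)
\]
defines a unitary representation of $SL_2(\R)$ on $L^2(d\theta)$. The measure $|\pi(A)f|^2d\theta$ is the image of $|f|^2d\theta$ under $A$. The link with negative moments is
\begin{equation}\label{eq:neg}
\|A\|^{-1}\le\int\|A^{-1}e_\theta\|^{-1}d\theta=\langle1,\pi(A)1\rangle .
\end{equation}
Put
\[
q_{l,n}=\big\|\esp\big[\pi(\T(n,-n))\ \big|\ \omega_j,\ |j|>l\big]\big\|\le1 .
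\]

\begin{lemma}\label{lem:gain}
There are $l\ge1$ and $\delta>0$ such that $\p[q_{l,n}>1-\delta]\le1/8$ for all large $n$.
\end{lemma}

\begin{proof}
Fix $\omega$ as in Lemma \ref{lem:noinv}. Let $d\zeta$ be the probability measure on $\Omega_l$ under which the free coordinates are independent with density $\rho$. By \eqref{eq:Sn} and unitarity,
\[
q_{l,n}=\Big\|\int\pi(S_n(\zeta))\,d\zeta\Big\| .
\]

Suppose that $\limsup_nq_{l,n}=1$. Along a subsequence, there are unit vectors $f_n,g_n$ with
\[
\int\|\pi(S_n(\zeta))f_n-g_n\|^2d\zeta\to0 .
\]
Pass to a further subsequence along which the integrand tends to $0$ almost everywhere, and $|f_n|^2d\theta$ and $|g_n|^2d\theta$ converge weakly to $\mu_l$ and $\mu_l'$. Then $S(\zeta)_*\mu_l=\mu_l'$ for almost every $\zeta$. By continuity this holds for every $\zeta\in\Omega_l$. The choice $\zeta=\omega$ shows that $\mu_l'=\mu_l$.

If this happened for infinitely many $l$, a weak limit of the $\mu_l$ would contradict Lemma \ref{lem:noinv}. So, almost surely, $\limsup_nq_{l,n}<1$ for all large $l$. Choose $l$ and then $\delta$ with $\p[\limsup_nq_{l,n}\ge1-\delta]<1/8$, and apply Fatou's lemma.
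\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:positive}]
Take $l,\delta$ from Lemma \ref{lem:gain}, and let $n$ be large. Cut $[0,2n^2]$ into $n$ blocks of length $2n$. Call the integers within distance $l$ of the centre of a block its \emph{core}.

Let $\omega'$ be an independent copy of $\omega$. Let $\omega^{(j)}$ be obtained from $\omega$ by substituting the values of $\omega'$ on every core except the $j$-th. It has the same law as $\omega$. Let $\widetilde\T_j$ be the transfer matrix of $V_{\omega^{(j)}}$ across the $j$-th block, and set $\widetilde\T=\widetilde\T_n\cdots\widetilde\T_1$.

Let $\mathcal G$ be generated by $\omega'$ and by the values of $\omega$ outside the cores. Given $\mathcal G$, the matrices $\widetilde\T_j$ are independent, though not identically distributed. Each number $q_j=\|\esp[\pi(\widetilde\T_j)\mid\mathcal G]\|$ has the law of $q_{l,n}$. By \eqref{eq:neg},
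\[
\esp\big[\|\widetilde\T\|^{-1}\ \big|\ \mathcal G\big]\le\prod_{j=1}^nq_j .
\]
By Markov's inequality, with probability at least $3/4$ half or more of the $q_j$ are at most $1-\delta$. Hence
\begin{equation}\label{eq:contr}
\p\big[\|\widetilde\T\|\le\e^{\sqrt n}\big]\le\tfrac14+\e^{\sqrt n}(1-\delta)^{n/2}.
\end{equation}

On the other hand, by \eqref{eq:local}, $\widetilde\T$ is the transfer matrix of a potential within $C\e^{-\sqrt{n-l}}$ of $V_\omega$ on $[0,2n^2]$. By \eqref{eq:slow}, we have $h_{2n^2}\le\log^2n$ with probability tending to $1$. On this event $\Gamma([0,2n^2],E)\le\e^{2\log^2n}$, so Lemma \ref{lem:general}(2) gives $\|\widetilde\T\|\le\e^{1+\log^2n}$. This contradicts \eqref{eq:contr} for large $n$.
\end{proof}

\subsection{Large deviations}\label{sec:LD}

We now convert the mean growth on a block into a negative moment bound, as in \cite[Section 4.2]{BMT}.

\begin{proof}[Proof of Proposition \ref{prop:LD}]
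Let $N=\ell^2$ with $\ell$ large, and let $\Lambda_j=[(j-1)\ell,j\ell]$ for $1\le j\le\ell$. Let $T_j$ be the transfer matrix across $\Lambda_j$, computed after setting $\omega_n=0$ whenever $\dist(n,\Lambda_j)\ge\ell$. This changes the potential on $\Lambda_j$ by at most $C\e^{-\sqrt\ell}$. Within each residue class of $j$ modulo $3$, the $T_j$ are independent. Also $0\le\log\|T_j\|\le C\ell$.

By \eqref{eq:Gtail}, the event $\mathcal A=\{\Gamma([0,N],E)\le\e^{\ell^{1/3}}\}$ fails with probability at most $C\e^{-\ell^{1/3}/3}$. On $\mathcal A$, Lemma \ref{lem:general}(2) shows that $\log\|T_j\|$ is within $1$ of $\log\|\T(j\ell,(j-1)\ell)\|$. Hence $\esp\log\|T_j\|\ge\ell L-2$. Moreover, on $\mathcal A$,
\begin{equation}\label{eq:glue}
\log\|\T(N,0)\|\ge\sum_j\log\|T_j\|-\ell-\ell^{4/3}.
\end{equation}

Since $\e^{-y}\le1-y+y^2$ for $y\ge0$, we have for $s>0$
\[
\esp\|T_j\|^{-3s}\le\exp\big(-3s(\ell L-2)+Cs^2\ell^2\big).
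\]
H\"older's inequality over the three classes gives
\[
\esp\prod_j\|T_j\|^{-s}\le\exp\big(-s\ell(\ell L-2)+Cs^2\ell^3\big).
\]
Take $s=c\epsilon/\ell$ with $c$ small. By Markov's inequality, $\sum_j\log\|T_j\|\le(L-\epsilon/2)N$ has probability at most $C\e^{-c'\ell}$. Together with \eqref{eq:glue}, this proves the claim.
\end{proof}

\section{Proof of dynamical localization}\label{sec:DL}

Let $I\subset\mathcal O$ be a compact interval. By Proposition \ref{prop:rate} and Theorem \ref{thm:positive}, we may fix $0<\epsilon<\frac12\min_IL$. We call $x\in\Z$ \emph{$(E,N)$-regular} if every solution at energy $E$ satisfies
\[
\|\Psi(x)\|\le\e^{-(L(E)-\epsilon)N}\max_\pm\|\Psi(x\pm N)\| .
\]
Theorem \ref{thm:DL} is deduced at the end of the section from the next estimate, which is uniform in the energy.

\begin{proposition}\label{prop:two}
Let $N$ be a perfect square, and let $x,y\in\Z$ with $|x-y|\ge10N$. With probability at least $1-C\e^{-N^{1/8}/2}$, for every $E\in I$ at least one of $x,y$ is $(E,N)$-regular.
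\end{proposition}

\begin{proof}
We may assume that $N$ is large. Put $\Lambda_x=[x-N-2,x+N+2]$. Say that $E$ is \emph{resonant} at $x$ if $\dist(E,\sigma(H_{\omega,\Lambda_x}))\le\e^{-N^{1/8}}$.

Choose a grid in $I$ with spacing $\e^{-3N^{1/8}}$. By Proposition \ref{prop:LD} and a union bound, outside an event of probability $C\e^{-N^{1/6}/4}$ we have
\[
\log\|\T(x\pm N,x;E')\|\ge(L(E')-\epsilon/4)N
\]
for all grid points $E'$, and likewise at $y$.

Suppose that $E\in I$ is not resonant at $x$. By Lemma \ref{lem:general}(1), $\Gamma([x-N,x+N],E)\le C\e^{2N^{1/8}}$. Lemma \ref{lem:general}(2) then allows us to compare $E$ with the nearest grid point. Since $L$ is uniformly continuous on $I$, we get $\log\|\T(x\pm N,x;E)\|\ge(L(E)-\epsilon/2)N$. By Lemma \ref{lem:general}(3), $x$ is $(E,N)$-regular. The same argument applies to $y$.

It remains to bound the probability that some $E\in I$ is resonant at both points. Let $S$ be the set of Lemma \ref{lem:wegner} for $\Lambda_x$ and $\ell=2N+4$. Then $\dist(S,\Lambda_y)\ge N$. Setting $\omega_n=0$ on $S$ therefore moves the eigenvalues of $H_{\omega,\Lambda_y}$ by at most $C\e^{-\sqrt N}$. The modified operator is independent of $\omega|_S$ and has at most $CN$ eigenvalues within distance $1$ of $I$. A double resonance forces one of them to lie within $3\e^{-N^{1/8}}$ of $\sigma(H_{\omega,\Lambda_x})$. By Lemma \ref{lem:wegner}, this has probability at most $CN^3\e^{-N^{1/8}}$.
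\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:DL}]
Choose a compact interval $I'\subset\mathcal O$ that contains $I$ in its interior. We may assume that $|x-y|\ge10$. Let $N$ be the largest perfect square not exceeding $|x-y|/10$, and work on the event of Proposition \ref{prop:two} for $I'$.

For large $R$, let $\psi_i$ be the normalized eigenfunctions of $H_{\omega,[-R,R]}$ with eigenvalues in $I'$. Any $g$ in their span satisfies $\|g''\|\le C\|g\|$, and hence $|g(t)|+|g'(t)|\le C\|g\|$. It follows that $\sum_i\|\Psi_i(t)\|^2\le C$ for all $t\in[-R,R]$. For each $i$, use the regularity of $x$ or of $y$, and then apply the Cauchy--Schwarz inequality. For $|f|\le1_{I'}$ this gives
\[
\|\chi_xf(H_{\omega,[-R,R]})\chi_y\|\le C\sum_i\|\Psi_i(x)\|\,\|\Psi_i(y)\|\le C\e^{-cN}.
\]

By strong resolvent convergence as $R\to\infty$, the same bound holds for $H_\omega$ when $f$ is continuous. It extends to Borel functions with $|f|\le1_I$ by approximation in $L^2$ of the spectral measures. Off the event we use $Q_\omega\le1$.
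\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:spec}

Almost surely, there are arbitrarily long stretches on which all the $|\omega_n|$ are arbitrarily small. Since $V_0=0$, it follows from \eqref{eq:local} that $V_\omega$ is arbitrarily small on arbitrarily long intervals. Weyl's criterion gives $[0,\infty)\subset\Sigma$.

Let $E\in J$. By Theorem \ref{thm:transparent}(3), every non-trivial solution has $\|\Psi\|$ bounded above and below. So $\int_0^R|\psi|^2$ is comparable to $R$, and no solution is subordinate at $+\infty$. By Gilbert's theorem \cite{Gi}, the singular part of the spectral measures is carried by the energies that admit a solution subordinate at both $+\infty$ and $-\infty$. This proves (1).

Let $I\subset\mathcal O$ be a compact interval. By Theorem \ref{thm:DL}, almost surely $\sum_xQ_\omega(x,y;I)^2<\infty$ for every $y$. For $g\in L^2(\R)$, the vector $\e^{-itH_\omega}1_I(H_\omega)\chi_yg$ then stays in a bounded region, uniformly in $t$, up to an arbitrarily small error. By the RAGE theorem, the spectrum in $I$ is pure point (see \cite[Appendix C]{BMT}). Countably many such intervals cover $\mathcal O$. The remaining set $\Sigma\setminus(J\cup\mathcal O)$ is countable and deterministic. It carries no spectral mass, because a fixed energy is almost surely not an eigenvalue of a one-dimensional ergodic operator \cite{PF}.

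We turn to the eigenfunctions. Fix $I$ and $\epsilon$ as in Section \ref{sec:DL}. By Proposition \ref{prop:two} and Borel--Cantelli, the following holds almost surely for all large squares $N$: for every $E\in I$ and every integer $y$ with $10N\le|y|\le N^3$, either $0$ or $y$ is $(E,N)$-regular.

Let $\psi$ be an eigenfunction with eigenvalue $E\in I$. Then $\Psi$ is bounded and $\Psi(0)\ne0$, so $0$ is not regular when $N$ is large. Hence all these $y$ are regular. Given an integer $x$ with $|x|$ large, let $N$ be the largest perfect square below $\sqrt{|x|}$. Starting from $x$, we can apply regularity $\lfloor|x|/N\rfloor-10$ times without leaving the above range. This gives
\[
\|\Psi(x)\|\le C\e^{-(L(E)-\epsilon)(|x|-11N)}.
\]
Since $V_\omega$ is bounded, the estimate extends to real $x$. Letting $\epsilon\to0$ along a sequence completes the proof of (2). \qed

\appendix

\section{General estimates}

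The following deterministic facts concern the quantity \eqref{eq:Gamma}.

\begin{lemma}\label{lem:general}
Let $|V|\le1$, $E\in I$, $\Lambda=[a,b]$, $\Lambda^+=[a-2,b+2]$ and $\Gamma=\Gamma(\Lambda,E)$. Let $x_1\le x_2\le x_3$ be points of $\Lambda$.
\begin{enumerate}
\item $\Gamma\le C\dist(E,\sigma(H_{\Lambda^+}))^{-2}$.
\item If $V-E$ is changed by at most $\eta$ on $\Lambda$, and $\eta|\Lambda|\Gamma\le1/4$, then $\log\|\T(x_3,x_1)\|$ changes by at most $1$.
\item Every solution satisfies
\[
\|\Psi(x_2)\|\le\Gamma\left(\frac{\|\Psi(x_1)\|}{\|\T(x_1,x_2)\|}+\frac{\|\Psi(x_3)\|}{\|\T(x_3,x_2)\|}\right).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Put $A=\T(x_1,x_2)$ and $B=\T(x_3,x_2)$, so that $\T(x_3,x_1)=BA^{-1}$. Recall that a matrix in $SL_2(\R)$ has the same norm as its inverse.

(1) Let $g=\|A\|\|B\|/\|BA^{-1}\|$. Then $1\le g\le\min(\|A\|,\|B\|)^2$. Choose unit vectors $v_\pm$ with $\|Av_-\|=\|A\|^{-1}$ and $\|Bv_+\|=\|B\|^{-1}$. We have
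\[
|\det(v_-,v_+)|=|\det(BA^{-1}Av_-,Bv_+)|\le1/g .
\]
So the signs can be chosen with $\|v_+-v_-\|\le2/g$. Let $\psi_\pm$ be the solutions with data $v_\pm$ at $x_2$.

Let $f$ be equal to $\psi_-$ on $[x_1-1,x_2]$ and to $\psi_+$ on $[x_2+1,x_3+1]$. Use fixed smooth cut-offs to pass from $\psi_-$ to $\psi_+$ on $[x_2,x_2+1]$, and to bring $f$ to zero on the two adjacent unit intervals. Then
\[
\|(H-E)f\|\le C\big(\|A\|^{-1}+\|B\|^{-1}+g^{-1}\big)\le Cg^{-1/2},
\qquad
\|f\|\ge\|\psi_-\|_{L^2(x_2-1,x_2)}\ge c .
\]
Hence $\dist(E,\sigma(H_{\Lambda^+}))\le Cg^{-1/2}$.

(2) Expand the perturbed transfer matrix in its Dyson series. The integrand of order $n$ contains $n+1$ unperturbed matrices over consecutive intervals. The product of their norms is at most $\Gamma^n\|\T(x_3,x_1)\|$. So the transfer matrix changes by at most $(\e^{\eta|\Lambda|\Gamma}-1)\|\T(x_3,x_1)\|\le\frac13\|\T(x_3,x_1)\|$.

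(3) Let $(v,v^\perp)$ be a positively oriented orthonormal basis. For every vector $y$,
\[
BA^{-1}y=\det(y,Av^\perp)Bv+\det(Av,y)Bv^\perp .
\]
Thus $\|A\|\|B\|/\Gamma\le\|BA^{-1}\|\le\|A\|\|Bv\|+\|Av\|\|B\|$. Take $v=\Psi(x_2)/\|\Psi(x_2)\|$.
\end{proof}

\section{The cut-off functions}

We recall the construction of almost analytic extensions of Gevrey functions \cite{Dy}, keeping track of the scale.

\begin{lemma}\label{lem:cutoff}
For $0<2\delta\le r\le r_0$ there is $\phi=\phi^*\in C^1_c(D_r)$, equal to $1$ on $D_{r-\delta/2}$ and with values in $[0,1]$ on $\R$, for which \eqref{eq:nu} holds.
\end{lemma}

\begin{proof}
The Gevrey class of order $3/2$ is not quasi-analytic. So there is $s:\R\to[0,1]$, equal to $1$ on $(-\infty,2/3]$ and to $0$ on $[5/6,\infty)$, with $|s^{(j)}|\le B^{j+1}(j!)^{3/2}$. Put
\[
\tilde s(x+iy)=\sum_{j\ge0}\frac{s^{(j)}(x)(iy)^j}{j!}\,s\big(2B\sqrt j\,|y|\big).
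\]
The $j$-th term and its gradient are at most $C(1+j)^22^{-j}$. Hence $\tilde s$ is bounded and $C^1$. It equals $1$ for $x\le2/3$ and $0$ for $x\ge5/6$. In $\bar\partial\tilde s$, the terms with $j+1\le(3B|y|)^{-2}$ telescope, so $|\bar\partial\tilde s|\le C\e^{-c/y^2}$.

Let $\phi$ be the sum, over the components $[a,b]$ of $J$, of
\[
\tilde s\Big(\frac{z-b-r+\delta}\delta\Big)\,\tilde s\Big(\frac{a-r+\delta-z}\delta\Big)\,s\Big(\frac{|\im z|-r+\delta}\delta\Big).
\]
The last factor is constant for $|\im z|\le\delta$. Therefore $|\bar\partial\phi|\le C\delta^{-1}\e^{-c\delta^2/(\im z)^2}$. Since $A/y-c\delta^2/y^2\le A^2/(4c\delta^2)$ for $y>0$, the bound \eqref{eq:nu} follows. The other properties are immediate from the formula.
\end{proof}

\end{document}
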